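\documentclass[11pt]{article}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathsf d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Isolated Singularities of Solutions to the CR Yamabe Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the growth of positive solutions of the CR Yamabe equation at an isolated singular point, on the Heisenberg group in every dimension and on arbitrary strictly pseudoconvex CR manifolds of dimension 3 and 5. A solution either extends smoothly or is bounded above and below by the scale-invariant power of the distance. These are the CR counterparts of the estimates of Caffarelli--Gidas--Spruck (1989), Marques (2008) and Xiong--Zhang (2022). We also classify the global singular solutions of small necksize: they are cylindrically symmetric, periodic, and determined up to dilation by their Pohozaev invariant. Every local singularity of small necksize converges to one of them at a power rate.
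\end{abstract}

\section{Introduction}

This paper is concerned with how a positive solution of the CR Yamabe equation can blow up at an isolated point. Let $(M,\theta)$ be a smooth strictly pseudoconvex pseudohermitian manifold of dimension $2n+1$, $n\ge1$, with Carnot--Carath\'eodory distance $d$. In a neighborhood $\Omega$ of a point $o$ we study
\begin{equation}\label{eq:main}
\cL_\theta u=u^p,\quad u>0\quad\text{in }\Omega\setminus\{o\},\qquad p=1+\frac2n,
\end{equation}
where $\cL_\theta$ is the CR invariant sub-Laplacian. The equation says that $u^{2/n}\theta$ has constant positive Webster scalar curvature. The model is the Heisenberg group $\Hn=\mathbb C^n\times\mathbb R$, on which our normalization of $\cL_\theta$ is
\[
\cL=-\frac1{4n^2}\sum_{j=1}^n(X_j^2+Y_j^2),\qquad X_j-iY_j=2(\partial_{z_j}+i\bar z_j\partial_t).
\]
For $\xi=(z,t)$ we write $|\xi|=(|z|^4+t^2)^{1/4}$, $B_r=\{|\xi|<r\}$ and $\delta_r\xi=(rz,r^2t)$. The manifold is \emph{spherical} near $o$ if it is locally CR equivalent to $\Hn$ there. In that case a conformal change allows us to take $\Omega\subset\Hn$, $o=0$ and $\cL_\theta=\cL$, and we always do so. Otherwise $\xi$ denotes pseudohermitian normal coordinates at $o$.

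The Riemannian problem is well understood. Caffarelli, Gidas and Spruck \cite{CGS} proved that, for a flat background, a non-removable singularity grows at exactly the scale-invariant rate and is asymptotic to a radial Fowler solution. Korevaar, Mazzeo, Pacard and Schoen \cite{KMPS} gave another proof and refined the asymptotics. General metrics were treated by Marques \cite{Mar} up to dimension 5 and by Xiong and Zhang \cite{XZ} in dimension 6. Recently Han, Jiang, Wang, Xiong and Zhang \cite{HJWXZ} reached the optimal dimension 29.

In the CR setting, Jerison and Lee \cite{JL88} classified the entire solutions of finite energy. The energy assumption was weakened or removed by Catino, Li, Monticelli and Roncoroni \cite{CLMR}, Flynn and V\'etois \cite{FV}, J.~Li \cite{Li}, and Li, Liu and Ma \cite{LLM}. For the blow-up analysis of smooth solutions, see \cite{QTW} and its references. Afeltra constructed solutions on $\Hn\setminus\{0\}$ which are periodic under dilations \cite{A1} or homogeneous \cite{A2}. For subcritical exponents, Ma and Ou \cite{MO} proved a pointwise bound near an isolated singularity. At the critical exponent we know of no earlier estimate for a general singular solution, even on $\mathbb H^1$.

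Our first theorem settles the questions of growth and removability.

\begin{thm}\label{thm:A}
Assume that $M$ is spherical near $o$, or that $n\le2$. A solution $u$ of \eqref{eq:main} extends smoothly across $o$ if and only if
\[
\liminf_{x\to o}d(x,o)^nu(x)=0 .
\]
Otherwise there are $c,C>0$ such that, near $o$,
\[
c\,d(x,o)^{-n}\le u(x)\le C\,d(x,o)^{-n}.
\]
\end{thm}

Thus $u^{2/n}\theta$ is either smooth or complete at the puncture. The second theorem identifies the profile when the lower constant is small. The Pohozaev invariant $\cE$ is defined in Section~\ref{sec:poh}.

\begin{thm}\label{thm:B}
For every $n\ge1$ there is $\varepsilon_0=\varepsilon_0(n)>0$ with the following properties.
\begin{enumerate}
\item[(i)] Let $u>0$ solve $\cL u=u^p$ in $\Hn\setminus\{0\}$, with $0<\inf|\xi|^nu<\varepsilon_0$. Then $u$ depends only on $|z|$ and $|t|$, and $\lambda^nu\circ\delta_\lambda=u$ for some $\lambda>1$. Two such solutions with the same Pohozaev invariant differ by a dilation.
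\item[(ii)] Under the assumptions of Theorem~\ref{thm:A}, let $0<\liminf_{\xi\to0}|\xi|^nu<\varepsilon_0$. Then there are a solution $u_*$ as in (i) and $\alpha>0$ such that
\[
u(\xi)=u_*(\xi)\bigl(1+O(|\xi|^\alpha)\bigr)\quad\text{as }\xi\to0.
\]
\end{enumerate}
\end{thm}

No symmetry is assumed in either theorem. The solutions of large period in \cite{A1} are examples for (i). We do not prove symmetry or convergence when the necksize is not small, and that question remains open.

Two tools of the Euclidean theory are missing. The first is reflection: the usual moving plane argument on $\Hn$ needs a symmetry assumption on the solution. For the upper bound we use instead the sign of the convex remainder of $u^p$ at a bubble. This idea appears in J.~Li \cite{Li}, who used it to isolate the bubbles among entire solutions, and in \cite{HJWXZ}, where it is combined with a positive outer flux for Riemannian singularities. Here a convex truncation of the bubble produces the flux. It also absorbs the curvature errors, without Green function estimates.

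The second is the classification of global singular solutions. On $\Hn$ even the cylindrically symmetric ones satisfy a partial differential equation. Liao and Ma \cite{LM} met the same obstacle for the boundary Yamabe equation. Building on Chen--Lin \cite{CL} and \cite{Mar}, they showed that a Pohozaev identity and one-dimensional estimates for an averaged profile give the lower bound without any classification. We follow their scheme in Section~\ref{sec:rem}. We then apply the same two tools to the \emph{difference} of two solutions, in order to carry information across a neck. Together with a balancing condition at each bubble, in the spirit of Schoen \cite{S}, this gives a contraction estimate. Its iteration, similar to that in \cite{KMPS}, proves Theorem~\ref{thm:B}.

The restriction $n\le2$ in the non-spherical case has the same origin as the restriction in \cite{LM}. Normal coordinates are flat to second order, and the absorption argument needs this order to be at least the growth exponent $n$.

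Section~\ref{sec:upper} contains the upper bound and the resulting Harnack and derivative estimates. The two theorems are proved in Section~\ref{sec:main}. Two technical estimates are deferred to the Appendix.

\section{The upper bound}\label{sec:upper}

\begin{thm}\label{thm:upper}
Under the assumptions of Theorem~\ref{thm:A}, $\limsup_{x\to o}d(x,o)^nu(x)<\infty$.
\end{thm}

\subsection{Notation and quoted results}

Put $q=|z|^2-it$, $\langle\xi\rangle=1+|\xi|$, and
\[
U=|1+q|^{-n},\qquad \Gamma=|\xi|^{-2n},\qquad f_s=e^{ns}f\circ\delta_{e^s},\qquad \Lambda f=\partial_sf_s|_{s=0}.
\]
Then $\cL U=U^p$, and $u\mapsto u_s$ preserves the equation $\cL u=u^p$. A \emph{bubble} is a left translate of some $U_s$. We write $\nabla_H=(X_j,Y_j)_j$ and use five known facts.

\smallskip\noindent
(F1) \emph{Every bounded positive solution of $\cL u=u^p$ on $\Hn$ is a bubble.} See \cite{CLMR} for $n=1$, \cite{FV} for $n=2$, and the preprints \cite[Theorem 1.1]{Li} and \cite{LLM} for all $n\ge2$.

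\smallskip\noindent
(F2) \emph{Normal coordinates} \cite[Section 2, in particular Proposition 2.5]{JL89}. These depend smoothly on their center $x$ and on a unitary frame at $x$. A change of frame acts unitarily on $z$, and $|\xi|\asymp d(\cdot,x)$. In these coordinates $\cL_\theta=\cL+\cR$, where
\[
\cR=\sum_{|\gamma|+j\le2}a_{\gamma j}\,\partial_{z,\bar z}^\gamma\partial_t^j,\qquad a_{\gamma j}\in C^\infty,\quad a_{\gamma j}=O(|\xi|^{|\gamma|+2j}).
\]
The dilation-invariant leading part $\cR^0$ of $\cR$ is a universal linear function of the Webster curvature tensor and the torsion at $x$.

Consequently $v=\mu^nu\circ\delta_\mu$ solves $(\cL+\cR_\mu)v=v^p$. The coefficients of $\cR_\mu$, and of its adjoint $\cR_\mu^*$ with respect to Lebesgue measure, are $O(\mu^2|\xi|^{|\gamma|+2j})$. Moreover $\mu^{-2}\cR_\mu\to\cR^0$ locally smoothly as $\mu\to0$. In the spherical case we use left translations as coordinates, and $\cR=0$.

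\smallskip\noindent
(F3) \emph{Local estimates} \cite{FS,JL87,CGL}. Nonnegative solutions of $(\cL+\cR_\mu)f=cf$ with $c$ bounded satisfy the Harnack inequality, and the interior subelliptic estimates hold. The constants are uniform for small $\mu$. In particular, local bounds on $f$ and $\cL f$ give a H\"older bound on $f$, and a H\"older bound on $\cL f$ then gives a Euclidean $C^{1,\alpha}$ bound for some $\alpha>0$.

\smallskip\noindent
(F4) \emph{B\^ocher and Liouville theorems} \cite{BLU}. A nonnegative solution of $\cL f=0$ in $\Hn\setminus\{0\}$ has the form $A+A'\Gamma$. The same therefore holds for solutions with $|f|\le C(1+\Gamma)$.

\smallskip\noindent
(F5) \emph{The Cayley transform} \cite{JL87,FL}. The map $\xi\mapsto\zeta=(2z,1-q)/(1+q)$ identifies $\Hn\cup\{\infty\}$ with the unit sphere $\Sp\subset\mathbb C^{n+1}$. It sends $0$ to $P=(0,\dots,0,1)$ and $\infty$ to $-P$. We regard functions on $\Sp$ as functions on $\Hn$ and put $\hat f=f/U$. The measure $d\sigma=U^{p+1}d\xi$ is rotation invariant, and
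\[
\cL f=U^pL\hat f ,
\]
where $L$ is the CR invariant sub-Laplacian of $\Sp$. It acts on spherical harmonics of bidegree $(j,k)$ by $(1+2j/n)(1+2k/n)$, and $L^{-1}$ has the integrable kernel $c_n|1-\zeta\cdot\bar\eta|^{-n}$. So $\ker(L-p)$ consists of the functions $\Re(\bar b\cdot\zeta)$, $b\in\mathbb C^{n+1}$. Note that $\widehat{\Lambda U}=n\Re\zeta_{n+1}$. The bubbles correspond to
\[
V_a(\zeta)=(1-|a|^2)^{n/2}\,|1-\bar a\cdot\zeta|^{-n},\qquad a\in\mathbb C^{n+1},\ |a|<1 .
\]
By conformal covariance, the kernel of $L_a=L-pV_a^{p-1}$ is the $(2n+2)$-dimensional space of directional derivatives $\partial_bV_a$ with respect to $a$. Finally, $\zeta\mapsto-\zeta$ induces the Kelvin transform $u\mapsto|\xi|^{-2n}u(\xi^*)$, where $|\xi^*|=1/|\xi|$. It preserves the equation $\cL u=u^p$ and the set of bubbles.

\subsection{Exclusion of blow-up}

\subsubsection{Step 1: Blow-up analysis}

\begin{lem}[Coarse bounds]\label{lem:coarse}
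A solution $u$ of \eqref{eq:main} lies in $L^p_{\rm loc}(\Omega)$, solves the equation across $o$ in the sense of distributions, and satisfies $u\ge m>0$ near $o$. Every nonnegative distributional solution of $(\cL+\cR_\mu)v=v^p$ in $B_{2r}$, with $\mu r$ small or $\cR=0$, satisfies
\begin{equation}\label{eq:morrey}
\int_{B_r}v\le Cr^{n+2}.
\end{equation}
\end{lem}

The proof is in the Appendix. After a conformal change we may assume, for Theorem~\ref{thm:upper}, that the Webster scalar curvature vanishes at $o$.

Suppose that $y_k\to o$ and $d(y_k,o)^nu(y_k)\to\infty$. With $r_k=d(y_k,o)/2$, let $x_k$ maximize $(r_k-d(x,y_k))^nu(x)$ over $\{d(x,y_k)\le r_k\}$. Put $r_k'=(r_k-d(x_k,y_k))/2$ and $\mu_k=u(x_k)^{-1/n}$. Then $r_k'/\mu_k\to\infty$, and $u\le2^nu(x_k)$ within distance $r_k'$ of $x_k$. Let $v_k=\mu_k^nu\circ\delta_{\mu_k}$ in coordinates centered at $x_k$. By (F3) and (F1), a subsequence converges to a bubble.

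A bubble has exactly one critical point, a strict maximum. We may therefore move $x_k$ by $O(\mu_k)$ to a local maximum point of $u$, and redefine $\mu_k$ and $v_k$. Then
\begin{equation}\label{eq:conv}
v_k\to U\ \text{ in }C^\infty_{\rm loc}(\Hn),\qquad v_k(0)=1,\qquad dv_k(0)=0 .
\end{equation}
Also $v_k\ge m\mu_k^n$ in $B_{r_0/\mu_k}$ for every small fixed $r_0$. So Theorem~\ref{thm:upper} follows from the next proposition with $R_k=r_0/\mu_k$.

\begin{prop}\label{prop:no}
There is no sequence of positive distributional solutions $v_k\in L^p(B_{2R_k})$ of $(\cL+\cR_k)v_k=v_k^p$, with $R_k\to\infty$, that satisfies \eqref{eq:conv} and one of the following conditions.
\begin{enumerate}
\item[(a)] $\cR_k=0$, and $v_k\ge R_k^{-n-1/2}$ in $B_{R_k}\setminus B_{R_k/2}$.
\item[(b)] $n\le2$, the Webster scalar curvature vanishes at $o$, $\cR_k=\cR_{\mu_k}$ with centers $x_k\to o$, $R_k=r_0/\mu_k$, and $v_k\ge m\mu_k^n$ in $B_{R_k}$. Here $r_0$ is sufficiently small in terms of $m$ and $(M,\theta)$.
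\end{enumerate}
\end{prop}

The proof occupies Steps 2--4. We drop the index $k$. For large $k$, the lower bound in (a) also holds in case (b).

\subsubsection{Step 2: Construction of an auxiliary function}

Put $\phi=v-U$ and $N=v^p-U^p-pU^{p-1}\phi$. Then
\begin{equation}\label{eq:phi}
(\cL+\cR_k-pU^{p-1})\phi=N-\cR_kU.
\end{equation}
By strict convexity $N\ge0$, and
\begin{equation}\label{eq:N}
N\asymp U^{p-2}\phi^2\ \text{ where }v\le2U,\qquad N\asymp\phi^p\ \text{ where }v>2U .
\end{equation}

Let $\Theta_0\in C^2[0,\infty)$ vanish on $[0,1]$, satisfy $\Theta_0''(r)=c(r-1)^n(2-r)$ on $[1,2]$, and have slope $1$ on $[2,\infty)$. This determines $c>0$. With $\tau=R^{-2n}$, set
\[
\Theta=\tau\,\Theta_0(U/\tau),\qquad \beta=\frac{1}{4n^2\tau}\,\Theta_0''(U/\tau)\,|\nabla_HU|^2\ge0 .
\]
The function $\Theta$ is supported in $B_R$, and $\Theta\asymp U$ in $B_{R/2}$. The function $\beta$ is $O(\tau R^{-2})$ and is supported in $B_R\setminus B_{R/2}$. Since $\cL\Theta=\Theta_0'(U/\tau)U^p-\beta$ has integral zero, $\int\beta\to\int U^p>0$. Define
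\[
F=\int\beta\phi,\qquad \mm=F+\int\Theta N .
\]
On the support of $\beta$ we have $U\le2\tau\le v/2$. Hence
\begin{equation}\label{eq:mass}
\mm\ge F\ge cR^{-n-1/2},\qquad\text{and}\quad \mm\ge c\,m\mu_k^n\ \text{ in case (b)},
\end{equation}
with $c=c(n)$.

\subsubsection{Step 3: The integral identity}

Let $g\in C^\infty(\Sp)$. By the formula for the Cayley transform,
\begin{equation}\label{eq:symbol}
|\partial^\gamma_{z,\bar z}\partial_t^j(g-g(-P))|\le C\langle\xi\rangle^{-1-|\gamma|-2j}.
\end{equation}
We claim that, in $B_R$,
\[
(\cL-pU^{p-1})(\Theta g)=U^p(L-p)g-g(-P)\beta+O(\tau\langle\xi\rangle^{-3}).
\]
Where $U\ge2\tau$, we have $\Theta=U-c'\tau$ with $c'$ constant, and the claim follows from (F5) and \eqref{eq:symbol}. In the rest of $B_R$, we have $\cL(\Theta g)=-g(-P)\beta+O(\tau R^{-3})$ and $U^p=O(\tau R^{-4})$.

By \eqref{eq:morrey} on dyadic balls and \eqref{eq:mass},
\begin{equation}\label{eq:small}
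\tau\int_{B_R}|\phi|\langle\xi\rangle^{-3}\le CR^{-n-1}\log R=o(\mm).
\end{equation}
Testing \eqref{eq:phi} with $\Theta g$ therefore gives
\begin{equation}\label{eq:identity}
\int_{B_R}\phi\,U^p(L-p)g=\int\Theta Ng+g(-P)F-E(g)+o(\mm),
\end{equation}
where $E(g)=\int\Theta g\,\cR_kU+\int\phi\,\cR_k^*(\Theta g)$. This term vanishes in case (a). The following estimate is proved in the Appendix.

\begin{lem}\label{lem:error}
In case (b), $E(g)=O(\mm)$ for every $g\in C^\infty(\Sp)$. For $g_0=\Re\zeta_{n+1}$, small $r_0$ and large $k$, one has $|E(g_0)|\le\mm/4$.
\end{lem}

\subsubsection{Step 4: The contradiction}

Take $g=g_0$ in \eqref{eq:identity}. Since $(L-p)g_0=0$ and $g_0(-P)=-1$, we get $\int\Theta N(1+g_0)\ge\mm/2$. The function $1+g_0$ tends to zero at infinity. So by \eqref{eq:N} there is a fixed radius $r_1$ with
\begin{equation}\label{eq:core}
\int_{B_{r_1}}\phi^2\ge c\,\mm .
\end{equation}
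In particular $\mm\to0$.

By \eqref{eq:N}, $\phi/\sqrt{\mm}$ is bounded in $L^2_{\rm loc}$. On compact sets $(\cL+\cR_k)\phi=c_k\phi-\cR_kU$, where $c_k=(v^p-U^p)/(v-U)$ is bounded with all its derivatives. By \eqref{eq:mass}, $\cR_kU/\sqrt\mm\to0$ in $C^\infty_{\rm loc}$. Along a subsequence, then, $\phi/\sqrt\mm\to\Phi$ in $C^1_{\rm loc}$. By \eqref{eq:core} and \eqref{eq:conv},
\[
\Phi\not\equiv0,\qquad \Phi(0)=0,\qquad d\Phi(0)=0 .
\]
Next, \eqref{eq:N} gives $|\phi|U^p\le C(UN)^{1/2}U^{(p+1)/2}+CUN$. Using this in $B_{R/2}$ and \eqref{eq:small} outside it, we find
\[
\int_{B_R\setminus B_r}|\phi|U^p\le C\sqrt\mm\,\Bigl(\int_{|\xi|>r}U^{p+1}\Bigr)^{1/2}+C\mm .
\]
So we may divide \eqref{eq:identity} by $\sqrt\mm$ and pass to the limit. The result is that $\hat\Phi\in L^1(\Sp)$ and $\int_\Sp\hat\Phi\,(L-p)g\,d\sigma=0$ for all smooth $g$. By (F5), $\hat\Phi=\Re(\bar b\cdot\zeta)$. This function vanishes at $P$ together with its differential, so $b=0$. The contradiction proves Proposition~\ref{prop:no} and Theorem~\ref{thm:upper}. \qed

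\subsection{Harnack inequality and derivative estimates}

Write $\varrho=|\xi|$ and $\cA=\{1/2\le\varrho\le2\}$. Let $\omega$ be the measure on $\partial B_1$ for which $d\xi=\varrho^{2n+1}d\varrho\,d\omega$. The \emph{profile} of a function $f$ is
\[
w_f(s)=\frac1\kappa\int_{\partial B_1}f_s\,|\nabla_H\varrho|^2d\omega,\qquad \kappa=\int_{\partial B_1}|\nabla_H\varrho|^2d\omega .
\]
We abbreviate $w=w_u$. By Theorem~\ref{thm:upper}, the functions $u_s$ are locally uniformly bounded in $\Hn\setminus\{0\}$ as $s\to-\infty$. The Harnack inequality, the interior estimates for $u_s/w(s)$, and (F2) give
\begin{equation}\label{eq:harnack}
u_s\asymp w(s)\ \text{ on }\cA,\qquad \|u_s\|_{C^k(\cA)}\le C_kw(s),\qquad \|\cL u_s-u_s^p\|_{C^1(\cA)}\le Ce^{2s}w(s).
\end{equation}
In particular $|w'|\le Cw$. Terms containing $e^{2s}$ are absent in the spherical case, here and below.

\section{Proof of the main theorems}\label{sec:main}

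\subsection{Pohozaev identity}\label{sec:poh}

Let $\Xi=\Lambda-n$ be the vector field generating the dilations. We have $[X_j,\Xi]=X_j$, $[Y_j,\Xi]=Y_j$ and $\operatorname{div}\Xi=2n+2=n(p+1)$. Regarding $\nabla_Hu$ as the vector field $\sum(X_ju)X_j+(Y_ju)Y_j$, we obtain
\[
\operatorname{div}\Bigl[\Lambda u\,\nabla_Hu-\Bigl(\frac12|\nabla_Hu|^2-\frac{4n^2}{p+1}u^{p+1}\Bigr)\Xi\Bigr]=-4n^2\Lambda u\,(\cL u-u^p).
\]
Hence the quantity
\[
\cE(u,s)=\frac1{n^2\kappa}\int_{\partial B_1}\Bigl(|\nabla_Hu_s|^2-2\Lambda u_s\,\nabla_Hu_s\cdot\nabla_H\varrho-\frac{8n^2}{p+1}u_s^{p+1}\Bigr)d\omega
\]
satisfies $\partial_s\cE=\frac8\kappa\int_{\partial B_1}\Lambda u_s(\cL u_s-u_s^p)\,d\omega$. By \eqref{eq:harnack},
\begin{equation}\label{eq:poh}
|\cE(u,s)|\le Cw(s)^2,\qquad |\partial_s\cE(u,s)|\le Ce^{2s}w(s)^2 .
\end{equation}
The \emph{Pohozaev invariant} is $\cE(u)=\lim_{s\to-\infty}\cE(u,s)$. Since $\Lambda(A+A'\Gamma)=n(A-A'\Gamma)$,
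\begin{equation}\label{eq:AB}
\text{the quadratic part of }\cE(\cdot,0)\text{ equals }4AA'\text{ at }A+A'\Gamma .
\end{equation}

For functions of $\varrho$ one has $-4n^2\cL\chi(\varrho)=|\nabla_H\varrho|^2\bigl(\chi''+\frac{2n+1}\varrho\chi'\bigr)$. Testing against these gives, for every smooth $f$,
\begin{equation}\label{eq:ode}
w_f''-n^2w_f=-\frac{4n^2}\kappa\int_{\partial B_1}\cL f_s\,d\omega .
\end{equation}
In particular $w''=(n^2+h)w$ with $|h|\le C(w^{2/n}+e^{2s})$.

\subsection{Removable singularities}\label{sec:rem}

\begin{lem}\label{lem:ode}
Let $w_*>0$ and $e^{s_*}$ be sufficiently small, and let $(a,b)$ be a component of $\{s<s_*:w(s)<w_*\}$.
\begin{enumerate}
\item[(i)] If $-\infty<a<b<s_*$, then $w$ has exactly one critical point $\bar s$ in $(a,b)$, and
\[
w(s)\asymp w(\bar s)e^{n|s-\bar s|}\ \text{ on }[a,b],\qquad \tfrac12w(\bar s)^2\le\cE(u,\bar s)\le2w(\bar s)^2 .
\]
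\item[(ii)] If $a=-\infty$, then $w(s)\asymp e^{ns}$ as $s\to-\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
On $(a,b)$ we have $w''\ge n^2w/4$. So $w$ is strictly convex, and by comparison
\[
w\le w_*\bigl(e^{-n(s-a)/2}+e^{-n(b-s)/2}\bigr).
\]
Hence $\int_a^b|h|\le C$. In case (i), put $y=w'/w$ and $y_0=n\tanh n(s-\bar s)$. For $s\ge\bar s$ we have $y\ge0$ and $(y-y_0)'=h-(y+y_0)(y-y_0)$. Therefore
\[
|y-y_0|(s)\le2\int_{\bar s}^se^{-n(s-r)}|h(r)|\,dr .
\]
Integrating gives $w\asymp w(\bar s)\cosh n(s-\bar s)$. The case $s\le\bar s$ is symmetric. In case (ii), $0\le y\le C$, and the same argument applies with $y_0=n$ and $\bar s=-\infty$.

Finally, suppose $w(\bar s)\to0$ and $\bar s\to-\infty$ along a sequence of critical points. By \eqref{eq:harnack} and (F4), $u_{\bar s}/w(\bar s)$ subconverges to $A+A'\Gamma$. The profile $Ae^{ns}+A'e^{-ns}$ has value $1$ and derivative $0$ at $s=0$, so $A=A'=1/2$. By \eqref{eq:AB}, $\cE(u,\bar s)/w(\bar s)^2\to1$.
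\end{proof}

An interval as in (i) will be called a \emph{neck}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Theorem~\ref{thm:upper} and \eqref{eq:harnack}, it suffices to show that $u$ extends smoothly if $\liminf_{s\to-\infty}w=0$. In that case $\cE(u)=0$ by \eqref{eq:poh}.

Suppose that $\limsup_{s\to-\infty}w>0$, and fix $w_*$ below this value. Then there are necks $(a,b)$ with $b\to-\infty$. In the spherical case $\cE(u,\bar s)=0$, which contradicts Lemma~\ref{lem:ode}(i). Now let $n\le2$ and put $\ell=\bar s-a$. By the lemma, $w(\bar s)\asymp e^{-n\ell}$ and $b-\bar s=\ell+O(1)$. Then \eqref{eq:poh} gives
\begin{align*}
w(\bar s)^2\le2\cE(u,\bar s)&\le Ce^{2a}+Cw(\bar s)^2\int_a^{\bar s}e^{2s+4(\bar s-s)}ds\\
&\le Ce^{2b-4\ell}+Cw(\bar s)^2e^{2\bar s+2\ell}\le Ce^{2b}w(\bar s)^2 .
\end{align*}
This is impossible as $b\to-\infty$.

Thus $w\to0$. By Lemma~\ref{lem:ode}(ii) and \eqref{eq:harnack}, $u$ lies between two positive constants near $o$. It is a distributional solution across $o$ by Lemma~\ref{lem:coarse}, so it is smooth by subelliptic regularity.
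\end{proof}

\subsection{Non-removable singularities with small necks}

Let $\cG$ be the set of positive solutions of $\cL u=u^p$ in $\Hn\setminus\{0\}$ that are not bubbles. Put $\iota(u)=\inf|\xi|^nu$.

\begin{lem}\label{lem:global}
Every $u\in\cG$ satisfies $\iota(u)>0$ and $|\xi|^nu\le C(n)$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:A} to $u$ and to its Kelvin transform. If one of them were smooth at $0$, it would be a bounded entire solution, and $u$ would be a bubble. So $|\xi|^nu$ lies between two positive constants.

If the upper constant were not uniform over $\cG$, Step 1 would give translates and dilates $v_k$ of elements of $\cG$ satisfying \eqref{eq:conv}. Each of them has $v_k\ge c_k|\xi|^{-n}$ near infinity. So condition (a) of Proposition~\ref{prop:no} holds if $R_k$ is chosen large enough, a contradiction.
\end{proof}

For $u\in\cG$, therefore, $\cE(u,s)$ is constant, and \eqref{eq:harnack} holds on the whole line with dimensional constants. So does Lemma~\ref{lem:ode}, with $s_*=\infty$ and a fixed $w_*=w_*(n)$. Define
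\[
\dd_R(u,\tilde u)=\sup\bigl\{|\log(\tilde u/u)(\xi)|:\ e^{-R}\le|\xi|\le e^R\bigr\}.
\]
Writing $q=e^{2s+i\varphi}$, we have $|\xi|^nU=(2\cosh2s+2\cos\varphi)^{-n/2}$ with $\cos\varphi\ge0$. So the only critical point of $w_U$ is $s=0$, and $w_U''(0)<0$.

The next two statements are proved in Sections~\ref{sec:chain} and~\ref{sec:claim}.

\begin{prop}\label{prop:chain}
If $u\in\cG$ and $\iota(u)$ is small, then $\cE(u)=\varepsilon^2$ with $\varepsilon\asymp\iota(u)$. Define $T$ by $4e^{-nT}=\varepsilon^2$. There are points $s_j$, $j\in\mathbb Z$, called peaks, such that
\begin{gather}
w'(s_j)=0,\qquad u_{s_j}=U+o(1)\ \text{ in }C^\infty_{\rm loc}(\Hn\setminus\{0\}),\qquad s_{j+1}-s_j=T+o(1),\label{eq:peaks}\\
w(s)\asymp\exp\bigl(-n\min_j|s-s_j|\bigr).\label{eq:shape}
\end{gather}
If $\tilde u$ is another such solution with the same invariant and with peaks $\tilde s_j$, then $\dd_{4T}(u_{s_j},\tilde u_{\tilde s_i})=o(1)$. The terms $o(1)$ tend to zero as $\varepsilon\to0$, uniformly in the solutions and in $i,j$.
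\end{prop}

The peaks are thus exactly the critical points of $w$ with value close to $w_U(0)$, and they are nondegenerate maxima.

\begin{claim}\label{claim}
For every $\vartheta>0$ there is $\varepsilon_1>0$ with the following property. Let $u\in\cG$ have $\iota(u)<\varepsilon_1$ and a peak at $0$. Let $\tilde u$ be smooth and positive on $\{|\log|\xi||\le4T+1\}$, with $w_{\tilde u}'(0)=0$ and $D:=\dd_{4T}(u,\tilde u)<\varepsilon_1$. Assume that
\begin{equation}\label{eq:approx}
\|\cL\tilde u_s-\tilde u_s^p\|_{C^1(\cA)}+|\cE(\tilde u,s)-\varepsilon^2|\le\varepsilon^4D\qquad\text{for }|s|\le4T .
\end{equation}
Then $\dd_{2T}(u,\tilde u)\le\vartheta D$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(i) Let $u,\tilde u$ be two such solutions with the same invariant. Both belong to $\cG$. Set
\[
d_j=\dd_{2T}(u_{s_j},\tilde u_{\tilde s_j}),\qquad D_j=\dd_{4T}(u_{s_j},\tilde u_{\tilde s_j}).
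\]
On $[T-2,T+2]$ the profiles of $u_{s_j}$ and $\tilde u_{\tilde s_j}$ differ by $O(d_j)$. By \eqref{eq:ode} so do their second derivatives, and hence their first derivatives. The next peak is uniformly nondegenerate, so
\begin{equation}\label{eq:gaps}
|(s_{j+1}-s_j)-(\tilde s_{j+1}-\tilde s_j)|\le Cd_j .
\end{equation}
The intervals of radius $2T$ about $\tilde s_i$, $|i-j|\le3$, cover the interval of radius $4T$ about $\tilde s_j$. Since $|\Lambda u|\le Cu$, \eqref{eq:gaps} yields
\begin{equation}\label{eq:cover}
D_j\le C_1\max_{|i-j|\le3}d_i,\qquad C_1=C_1(n).
\end{equation}
Take $\vartheta=1/(2C_1)$. For small $\varepsilon_0$, Proposition~\ref{prop:chain} shows that Claim~\ref{claim} applies for every $j$. Hence $\sup_jd_j\le\frac12\sup_jd_j<\infty$, and all $d_j$ vanish. By \eqref{eq:gaps}, $u_{s_0}=\tilde u_{\tilde s_0}$.

This proves uniqueness. Taking $\tilde u=u$ and $\tilde s_j=s_{j+1}$ gives periodicity, with period $T_*=s_1-s_0$ in $s$. Taking $\tilde u(z,t)=u(Az,t)$ with $A$ unitary, or $\tilde u(z,t)=u(\bar z,-t)$, gives the symmetry, because these solutions have the same profile and invariant as $u$.

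(ii) Let $\mathcal K$ be the set of limit points of $u_s$ in $C^\infty_{\rm loc}(\Hn\setminus\{0\})$ as $s\to-\infty$. By Theorem~\ref{thm:A} and \eqref{eq:harnack}, it is a compact, connected, dilation-invariant subset of $\cG$. The invariant equals $\cE(u)$ on $\mathcal K$. The subset where $\iota<\varepsilon_0$ is nonempty and open. By (i) it is one periodic orbit, so it is also closed. Thus $\mathcal K$ consists of the dilates of one solution $u_*$, which we normalize to have peaks $jT_*$.

It follows that the critical points of $w$ near $-\infty$ with value close to $w_U(0)$ form a sequence $\tilde s_j$, $j\le0$. As $j\to-\infty$, it satisfies $u_{\tilde s_j}\to u_*$ and $\tilde s_{j+1}-\tilde s_j\to T_*$. Define $d_j,D_j$ as before for the pair $(u_*,u_{\tilde s_j})$. Both tend to zero.

Now $\varepsilon$ is fixed, and $C'$ may depend on $u$. By \eqref{eq:harnack}, the estimates \eqref{eq:gaps} and \eqref{eq:cover} hold with the additional term $C'e^{2\tilde s_j}$. By \eqref{eq:harnack} and \eqref{eq:poh}, the left side of \eqref{eq:approx} is at most $C'e^{2\tilde s_j}$. So either $D_j\le C'\varepsilon^{-4}e^{2\tilde s_j}$, or Claim~\ref{claim} applies. In both cases
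\[
\sup_{i\le j}d_i\le\tfrac12\sup_{i\le j+3}d_i+C'e^{2\tilde s_j}
\]
for all sufficiently negative $j$. Hence $d_j=O(e^{\alpha\tilde s_j})$ for some $\alpha\in(0,2)$. By \eqref{eq:gaps}, $\tilde s_j-jT_*$ converges at the same rate to a limit $s_\infty$. Therefore $u=(u_*)_{-s_\infty}\bigl(1+O(|\xi|^\alpha)\bigr)$.
\end{proof}

\subsection{Chains of bubbles: proof of Proposition~\ref{prop:chain}}\label{sec:chain}

\noindent\textbf{1. Necks and gaps.}
Every component of $\{w<w_*\}$ is bounded. Otherwise $w''\ge n^2w/4$ on a half-line would force the bounded function $w$ to tend to zero, contrary to $\iota(u)>0$. For small $\iota(u)$ there is at least one neck. By Lemma~\ref{lem:ode}(i), $\cE(u)=\varepsilon^2>0$, and every neck has minimum comparable to $\varepsilon$ and length $T+O(1)$. In particular $\varepsilon\asymp\iota(u)$.

Take any sequence of solutions with $\varepsilon\to0$, dilated so that $0$ is an endpoint of a neck. A subsequence converges to a positive solution whose profile tends to zero at one end of the line. By Lemma~\ref{lem:global} the limit is a bubble, so its profile tends to zero at both ends. Hence, for small $\varepsilon$, every neck has another neck within bounded distance on each side.

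Choose a point $s_j$ in each gap between consecutive necks. Then \eqref{eq:shape} holds, $s_{j+1}-s_j=T+O(1)$, and every limit of the functions $u_{s_j}$ as $\varepsilon\to0$ is a bubble.

\medskip
\noindent\textbf{2. The bubbles are centered.}
Consider a sequence with $\varepsilon\to0$, $s_0=0$ and $\hat u\to V_{a_0}$ away from $\pm P$. Norms $\|\cdot\|_1$ are taken in $L^1(\Sp,\sigma)$.

The operator $L^{-1}$ is compact on $L^1$, since truncating its kernel approximates it in norm by operators with continuous kernels. So $L^{-1}L_{a_0}$ is Fredholm on $L^1$ and is bounded below on a closed complement of $K=\ker L_{a_0}$. By perturbation,
\begin{equation}\label{eq:L1}
\|\rho\|_1\le C\|L_a\rho\|_1\qquad\text{for smooth }\rho\perp K\text{ and }a\text{ near }a_0 .
\end{equation}

Let $\chi$ be a cutoff in $s=\log|\xi|$ with bounded derivatives, equal to $1$ for $|s|\le3T/2$ and to $0$ for $|s|\ge3T/2+1$. Put $f=\chi\hat u$ and $\gamma=Lf-f^p$. By (F5), for functions $\psi$ on $\Hn$,
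\begin{equation}\label{eq:weights}
|\hat\psi|^pd\sigma\asymp e^{-n|s|}|\psi_s|^pd\omega\,ds,\qquad |L\hat\psi-\hat\psi^p|\,d\sigma\asymp e^{-n|s|}|\cL\psi_s-\psi_s^p|\,d\omega\,ds ,
\end{equation}
the second for $\psi\ge0$. Hence $f\to V_{a_0}$ in $L^p$, and $\|\gamma\|_1\le Ce^{-3nT/2}\le C\varepsilon^3$.

By the inverse function theorem there is a unique $a$ near $a_0$ such that $\rho=f-V_a\perp K$. It is a Lipschitz function of $f\in L^1$, and $a\to a_0$. We have
\begin{equation}\label{eq:rho}
L_a\rho=N+\gamma,\qquad N=f^p-V_a^p-pV_a^{p-1}\rho\ge0 .
\end{equation}
Put $\mm=\|N\|_1$, so that $\mm\to0$. For $|s-s_1|\le1$ the function $f$ is large, and $N\ge f^p/2$. Thus \eqref{eq:weights} gives $\mm\ge c\varepsilon^2$. It follows that $\|\gamma\|_1=o(\mm)$ and, by \eqref{eq:L1}, $\|\rho\|_1\le C\mm$.

On compact subsets of $\Sp\setminus\{\pm P\}$ we have $N\le C\rho^2=o(1)|\rho|$. So $N\,d\sigma/\mm$ subconverges to a probability measure $\nu$ on $\{P,-P\}$. Pairing \eqref{eq:rho} with the kernel of $L_a$ gives
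\begin{equation}\label{eq:balance}
\int_\Sp(N+\gamma)\,\partial_bV_a\,d\sigma=0\qquad\text{for all }b\in\mathbb C^{n+1}.
\end{equation}
For entire solutions, with $\gamma=0$, this is the barycentre identity of \cite{Li}. In the limit it says that $a_0$ is a critical point of $a\mapsto\int V_a\,d\nu$.

Write $a=(a',a_{n+1})$. Both functions
\[
V_a(\pm P)=(1-|a|^2)^{n/2}|1\mp a_{n+1}|^{-n}
\]
have negative derivatives with respect to $|a'|^2$ and $(\Im a_{n+1})^2$. Hence $a_0\in\mathbb RP$, which means that the limit is a dilate of $U$. Since $w_U$ has a nondegenerate maximum, we can move each $s_j$ by a bounded amount so that the first two statements of \eqref{eq:peaks} hold.

\medskip
\noindent\textbf{3. Passage through a neck.}
We state the estimate in a form that also applies to differences of solutions.

\begin{lem}\label{lem:neck}
Consider a sequence with $\varepsilon\to0$ and consecutive peaks $0$ and $\ell$. Let $\phi$ be a sequence of smooth functions such that, for some fixed $\alpha>0$,
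\begin{equation}\label{eq:hyp}
\|\phi_s\|_{C^{1,\alpha}(\cA)}\le Cw(s),\qquad \|\cL\phi_s\|_{L^\infty(\cA)}\le Cw(s)^p
\end{equation}
for $0\le s\le\ell$. Suppose that $\phi\to\Phi$ and $\phi_\ell\to\Psi$ in $C^1_{\rm loc}(\Hn\setminus\{0\})$, with $\hat\Phi,\hat\Psi\in C^\infty(\Sp)$. If $s\to\infty$ and $\ell-s\to\infty$, then
\[
\phi_s=\hat\Psi(P)\,e^{-n(\ell-s)}+\hat\Phi(-P)\,e^{-ns}\,\Gamma+o(w(s))\quad\text{in }C^1(\cA).
\]
\end{lem}

\begin{proof}
Put $y_\pm=\frac12(w_\phi\pm w_\phi'/n)$. By \eqref{eq:ode}, $|(e^{\mp ns}y_\pm)'|\le Ce^{\mp ns}w^p$. By \eqref{eq:shape}, $w\asymp e^{-ns}+e^{-n(\ell-s)}$. Since $np=n+2$, integration gives, for $r\le s\le\ell-r$,
\begin{align*}
y_-(s)&=e^{-ns}\,e^{nr}y_-(r)+O(e^{-2r}w(s)),\\
y_+(s)&=e^{-n(\ell-s)}\,e^{nr}y_+(\ell-r)+O(e^{-2r}w(s)).
\end{align*}
As $r\to\infty$, we have $e^{nr}\Phi_r\to\hat\Phi(-P)\Gamma$ and $e^{nr}\Psi_{-r}\to\hat\Psi(P)$ in $C^1(\cA)$. Let first $\varepsilon\to0$ and then $r\to\infty$. We obtain
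\[
y_-(s)=\hat\Phi(-P)e^{-ns}+o(w(s)),\qquad y_+(s)=\hat\Psi(P)e^{-n(\ell-s)}+o(w(s)).
\]
By \eqref{eq:hyp} and \eqref{eq:shape}, $\phi_s/w(s)$ subconverges in $C^1_{\rm loc}$ to a solution of $\cL f=0$ bounded by $C(1+\Gamma)$. By (F4) the limit is $A+A'\Gamma$. Its profile shows that $A=\lim y_+(s)/w(s)$ and $A'=\lim y_-(s)/w(s)$.
\end{proof}

Taking $\phi=u$ gives
\begin{equation}\label{eq:uneck}
u_s=e^{-n(\ell-s)}+e^{-ns}\Gamma+o(w(s)).
\end{equation}
At $s=\ell/2$, \eqref{eq:AB} yields $\varepsilon^2=4e^{-n\ell}(1+o(1))$, that is, $\ell=T+o(1)$.

Along a subsequence, any sequence of values of $s$ either stays within bounded distance of a peak or moves away from all peaks. In the first case \eqref{eq:peaks} determines $u_s$ up to a factor $1+o(1)$, and in the second case \eqref{eq:uneck} does. This proves the assertion about $\dd_{4T}$, and with it Proposition~\ref{prop:chain}. \qed

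\subsection{The contraction estimate: proof of Claim~\ref{claim}}\label{sec:claim}

Take a sequence of pairs with $\varepsilon\to0$, $0<D\to0$ and $s_0=0$. Put $\phi=(\tilde u-u)/D$. We must show that, along a subsequence, $\phi/u\to0$ uniformly for $|\log|\xi||\le2T$.

We have $|\phi|\le2u$ and
\[
\cL\phi_s=\phi_s\int_0^1p\,(u_s+rD\phi_s)^{p-1}dr+O(\varepsilon^4),
\]
where the error is measured in $C^1(\cA)$. Since $w\ge c\varepsilon$ and $p\le3$, (F3) shows that \eqref{eq:hyp} holds for $|s|\le4T-2$.

\medskip
\noindent\textbf{1. The limit at a peak is a multiple of $\Lambda U$.}
Fix $|j|\le2$. Apply the construction in part 2 of Section~\ref{sec:chain} to $u_{s_j}$, with $a_0=0$. Apply it with the same cutoff to $\tilde u_{s_j}$, and mark the resulting objects with tildes. By \eqref{eq:approx}, \eqref{eq:weights} and \eqref{eq:hyp},
\[
|\tilde f-f|\le2Df,\qquad |\tilde a-a|\le CD,\qquad \|\tilde\gamma-\gamma\|_1\le CD\varepsilon^3=o(D\mm).
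\]

Let $\eta>0$ be small. Near $(V,\rho)=(1,0)$, the function $(V+\rho)^p-V^p-pV^{p-1}\rho$ is comparable to $\rho^2$. Its $V$-derivative is $O(\rho^2)$ and its $\rho$-derivative is $O(|\rho|)$. Where $|\rho|>\eta$, we have instead $N\ge c_\eta(1+f^p)$ and $|\tilde N-N|\le CD(1+f^p)$. Therefore
\begin{equation}\label{eq:dN}
|\tilde N-N|\le
\begin{cases}
CDN+C(|\rho|+D)\,|\tilde\rho-\rho|&\text{where }|\rho|\le\eta,\\
C_\eta DN&\text{where }|\rho|>\eta .
\end{cases}
\end{equation}
Subtracting the two equations \eqref{eq:rho} gives
\[
L_{\tilde a}(\tilde\rho-\rho)=(\tilde N-N)+(\tilde\gamma-\gamma)+p\,(V_{\tilde a}^{p-1}-V_a^{p-1})\rho .
\]
Use \eqref{eq:L1}, \eqref{eq:dN} and $\|\rho\|_1\le C\mm$, and fix $\eta$ small enough to absorb the term in $\tilde\rho-\rho$. The result is
\[
\|\tilde\rho-\rho\|_1+\|\tilde N-N\|_1\le CD\mm .
\]
On a compact subset of $\Sp\setminus\{\pm P\}$, $\rho\to0$ uniformly and $N$ has integral $o(\mm)$. By \eqref{eq:dN}, $|\tilde N-N|$ has integral $o(D\mm)$ there.

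Pass to a subsequence with $(\tilde a-a)/D\to b$. Since $\mm\to0$,
\[
(\tilde f-f)/D\to\partial_bV_0=n\Re(\bar b\cdot\zeta)\quad\text{in }L^1 .
\]
Put $b^\perp=b-(\Re b_{n+1})P$. Subtracting the two identities \eqref{eq:balance} in this direction gives
\[
\int_\Sp(\tilde N-N+\tilde\gamma-\gamma)\,\partial_{b^\perp}V_{\tilde a}\,d\sigma+\int_\Sp(N+\gamma)\bigl(\partial_{b^\perp}V_{\tilde a}-\partial_{b^\perp}V_a\bigr)d\sigma=0 .
\]
The first integral is $o(D\mm)$, because $\partial_{b^\perp}V_0$ vanishes at $\pm P$. Dividing by $D\mm$, we get $\int\partial_b\partial_{b^\perp}V_0\,d\nu=0$. On the other hand,
\[
V_a(\pm P)=1\pm n\Re a_{n+1}+\frac{n^2}2(\Re a_{n+1})^2-\frac n2|a'|^2-n(\Im a_{n+1})^2+O(|a|^3).
\]
So $\partial_b\partial_{b^\perp}V_0=-n|b'|^2-2n(\Im b_{n+1})^2$ at both poles. Hence $b=\lambda_jP$ with $\lambda_j$ real, and
\[
\phi_{s_j}\to\lambda_j\Lambda U\quad\text{in }C^1_{\rm loc}(\Hn\setminus\{0\}).
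\]

\medskip
\noindent\textbf{2. The multiples vanish.}
The profile of $\Lambda U$ is $w_U'$. The condition $w_\phi'(0)=0$ therefore gives $\lambda_0w_U''(0)=0$, so $\lambda_0=0$.

For $-2\le j\le1$, let $s$ be the midpoint of $[s_j,s_{j+1}]$. Since $\widehat{\Lambda U}(\pm P)=\pm n$, Lemma~\ref{lem:neck} gives, in $C^1(\cA)$,
\[
u_s=\frac\varepsilon2\bigl(1+\Gamma+o(1)\bigr),\qquad \phi_s=\frac{n\varepsilon}2\bigl(\lambda_{j+1}-\lambda_j\Gamma+o(1)\bigr).
\]
Polarizing \eqref{eq:AB}, we obtain
\[
\frac{\cE(\tilde u,s)-\cE(u,s)}{D}=n\varepsilon^2\bigl(\lambda_{j+1}-\lambda_j+o(1)\bigr)+O(D\varepsilon^2+\varepsilon^{p+1}).
\]
The left side is $O(\varepsilon^4)$ by \eqref{eq:approx}. Thus $\lambda_{j+1}=\lambda_j$, and $\lambda_j=0$ for $|j|\le2$.

Hence $\phi/u\to0$ within bounded distance of these five peaks. Lemma~\ref{lem:neck}, with $\Phi=\Psi=0$, gives the same conclusion in the necks between them. Since $s_{\pm2}=\pm2T+o(1)$, the claim follows. \qed

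\appendix
\section{Proof of Lemmas~\ref{lem:coarse} and~\ref{lem:error}}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
Let $\chi$ be a cutoff at scale $r$, supported where the equation holds. By (F2),
\[
|(\cL+\cR_\mu^*)\chi^{n+2}|\le Cr^{-2}\chi^n=Cr^{-2}(\chi^{n+2})^{1/p}.
\]
Testing the equation and using H\"older's inequality gives $\int v^p\chi^{n+2}\le Cr^n$, and then $\int_{\{\chi=1\}}v\le Cr^{n+2}$. This proves \eqref{eq:morrey}. Applied to $u$ on dyadic annuli about $o$, it shows that $u^p$ is integrable near $o$ and that $r^{-2}\int_{B_{2r}\setminus B_r}u\to0$. Cutting off a test function near $o$ then shows that the equation holds across $o$.

For the lower bound, put $\psi=|\xi|^{-1}-\eta|z|^2|\xi|^{-3}$. Since $|\nabla_H\varrho|=|z|/|\xi|$,
\[
4n^2|\xi|^3\cL\psi=(2n-1)\frac{|z|^2}{|\xi|^2}+4n\eta+O\Bigl(\eta\frac{|z|^2}{|\xi|^2}\Bigr).
\]
For small $\eta$ we therefore have $\psi\asymp|\xi|^{-1}$ and $\cL_\theta\psi>0$ near $o$. For large $A$, the function $\psi_0=1+A|z|^2$ satisfies $\cL_\theta\psi_0\le0$ near $o$.

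Choose a small $r$, and then $m>0$ with $u\ge m\psi_0$ on $\partial B_r$. The quotient $(u-m\psi_0)/\psi$ has nonnegative lower limit at $o$. Suppose it had a negative minimum $-\lambda$ in $B_r\setminus\{0\}$. Then $u-m\psi_0+\lambda\psi$ would have an interior zero minimum, where $\cL_\theta$ of it must be nonpositive. But $\cL_\theta(u-m\psi_0+\lambda\psi)>0$. Hence $u\ge m$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:error}]
Write $\mu=\mu_k$, and let $p'=(n+2)/2$ be the exponent conjugate to $p$. On $[1,2]$ we have $\Theta_0+\Theta_0'+\Theta_0''\le C\Theta_0^{1/p}$. With (F2) and \eqref{eq:symbol}, this gives
\[
|\cR_kU|\le C\mu^2U,\qquad |\cR_k^*(\Theta g)|\le C\mu^2\,\Theta^{1/p}U^{1/p'}\quad\text{in }B_R,
\]
where $C$ does not depend on $r_0$.

Consider first $\int\phi\,\cR_k^*(\Theta g)$. By \eqref{eq:N}, H\"older's inequality and \eqref{eq:mass}, the set $\{v>2U\}$ contributes at most
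\[
C\mm^{1/p}\Bigl(\mu^{n+2}\int_{B_R}U\Bigr)^{1/p'}\le C\mm^{1/p}(r_0^2\mu^n)^{1/p'}\le C(r_0^2/m)^{1/p'}\,\mm .
\]
For $g=g_0$ and small $r_0$, this is at most $\mm/8$.

On $\{v\le2U\}$ we have $U\ge m\mu^n/2$. So there $|\xi|\le C\mu^{-1/2}$ and $\Theta\asymp U$. By \eqref{eq:N}, this set contributes at most
\[
C\mu^2\sqrt\mm\,\Bigl(\int_{|\xi|\le C\mu^{-1/2}}U^{3-p}\Bigr)^{1/2}\le C\sqrt\mm\,\mu^{(n+1)/2}=o(\mm).
\]

It remains to estimate $\int\Theta g\,\cR_kU$, which is bounded by $C\mu^2\int_{B_R}U^2$. If $n=1$, this is $O(\mu^2\log R)=o(\mm)$. If $n=2$, then $U\in L^2$, and the term is $O(\mu^2)=O(\mm)$. In that case dominated convergence also gives
\[
\mu^{-2}\int\Theta g_0\,\cR_kU\to\frac1n\int_{\Hn}\Lambda U\,\cR^0U ,
\]
with $\cR^0$ taken at $o$. By (F2) this limit is a linear function of the curvature tensor and the torsion at $o$. It does not depend on the unitary frame, because $U$ and $\Lambda U$ are unitarily invariant. We may thus replace both tensors by their averages over the unitary group. The torsion averages to zero. The curvature tensor averages to a fixed tensor times the Webster scalar curvature, which vanishes at $o$. So the limit is zero, and $\int\Theta g_0\,\cR_kU=o(\mm)$.
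\end{proof}

\end{document}
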